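\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Real}{\mathbb R}
\newcommand{\Hyp}{\mathbb H^3}
\newcommand{\Lie}{\mathcal L}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title[Uniqueness of expanding Ricci solitons]{Uniqueness of three-dimensional asymptotically conical expanding Ricci solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a three-dimensional asymptotically conical gradient expanding Ricci soliton is determined by its asymptotic cone and by the topology of the filling. No sign condition is imposed on the curvature. We show that every such soliton has index and nullity zero, and that the map sending a soliton to its cone has degree one precisely when the filling carries a convex cocompact hyperbolic metric. As an application, each cone over a two-sphere is the asymptotic cone of exactly one expanding soliton.
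\end{abstract}

\maketitle

\section{Introduction}
A complete Riemannian manifold $(M,g)$ together with a function $f$ is a \emph{gradient expanding Ricci soliton}, or \emph{expander}, if
\begin{equation}\label{SolEqn}
\Ric+\tfrac12 g=\nabla^2 f.
\end{equation}
If $\Phi_\tau$ denotes the flow of $\nabla f$, then $g(t)=t\,\Phi_{-\log t}^*g$, $t>0$, is a Ricci flow. Expanders are the natural candidates for continuing a Ricci flow out of a conical singularity, and so one would like to know how many of them are asymptotic to a given cone.

Let $X$ be a compact, connected, orientable three-manifold with interior $M$ and non-empty boundary $\Sigma$. Identify a collar of $\Sigma$ with $(1,\infty]\times\Sigma$ and call the first coordinate $r$. For $\gamma$ in the space $\mathrm{Met}(\Sigma)$ of smooth metrics on $\Sigma$, let $g_\gamma=dr^2+r^2\gamma$. An expander $(M,g,f)$ is \emph{asymptotic to the cone over $\gamma$} if, for large $r$ and all $j\geq 0$,
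\begin{equation}\label{ACEqn}
\nabla f=\tfrac12 r\partial_r \quad\mbox{and}\quad |\nabla^j_{g_\gamma}(g-g_\gamma)|_{g_\gamma}=O(r^{-2-j}).
\end{equation}
Every expander whose curvature decays quadratically with derivatives has such coordinates \cite{CDS}. Two of these expanders are \emph{equivalent} if they differ by a diffeomorphism of $M$ that is the identity outside a compact set. Let $\mathcal E(X)$ be the set of equivalence classes and let
$$
\Pi\colon\mathcal E(X)\to\mathrm{Met}(\Sigma)
$$
send an expander to $\gamma$. The uniqueness problem for expanders asks whether $\Pi$ is injective.

Angenent--Knopf \cite{AK} showed that uniqueness fails in dimensions five and higher. In dimension four the question is posed by Bamler--Chen \cite[Section 1.4]{BC}, and Deruelle--Schulze \cite{DS} study it in general by means of a relative entropy. The positive results assume either a K\"ahler structure \cite{CDS} or a sign on the curvature. Chodosh \cite{Cho} proved that positively curved expanders asymptotic to round cones are rotationally symmetric, and Deruelle \cite{Der} proved existence and uniqueness among expanders with non-negative curvature operator. Combined with work of Chan--Ma--Zhang \cite{CMZ}, this settles the three-dimensional problem when $\Sigma$ is a sphere and $\gamma$ has Gauss curvature at least one. For arbitrary links, Lott--Wilson \cite{LW} constructed formal solutions. In this paper we solve the three-dimensional problem for all cones and all fillings. Call $X$ \emph{admissible} if it is irreducible and $\pi_1(X)$ has no subgroup isomorphic to $\mathbb Z^2$.

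\begin{thm}\label{MainThm}
If $X$ is admissible, then $\Pi\colon\mathcal E(X)\to\mathrm{Met}(\Sigma)$ is a bijection. Otherwise, $\mathcal E(X)$ is empty.
\end{thm}

Thus expanders are classified by their cones in the way that convex cocompact hyperbolic manifolds are classified by their conformal boundaries. The proof starts from an idea of Bernstein--Wang \cite{BW}. Building on work of White \cite{White}, they showed that, when the projection to the asymptotic cone is proper, the count
\begin{equation}\label{DegEqn}
\deg=\sum_{p\in\Pi^{-1}(\gamma)}(-1)^{\mathrm{ind}(p)}
\end{equation}
of self-expanders of mean curvature flow does not depend on the cone. They then evaluated it at a very narrow cone. Bamler--Chen \cite{BC} constructed such a degree for four-dimensional expanders of non-negative scalar curvature. A degree gives uniqueness only when there is no cancellation in \eqref{DegEqn}, and our main new observation is that in dimension three there never is.

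\begin{thm}\label{StableThm}
On any three-dimensional expander, every compactly supported symmetric two-tensor $k$ satisfies
$$
\int_M\left(|\nabla k|^2-2\langle\Rm(k),k\rangle\right)e^f\,dV\geq\frac14\int_M|k|^2e^f\,dV.
$$
\end{thm}

We evaluate the degree at very wide cones. There every expander turns out to consist of an almost hyperbolic core and standard ends, and the count is decided by the rigidity theory of Kleinian groups. Properness comes from a second fact special to dimension three: the metric $e^{2f}g$ always has negative sectional curvature.

When the link has low genus, Theorem \ref{MainThm} gives a classification with no hypothesis on the filling.

\begin{thm}\label{AppThm}
For each metric $\gamma$ on $S^2$ there is, up to isometry, exactly one expander asymptotic to the cone over $\gamma$. It is diffeomorphic to $\Real^3$, and every isometry of $\gamma$ extends to it. For each metric $\gamma$ on $T^2$, every expander asymptotic to the cone over $\gamma$ is an open solid torus, and there is exactly one for each choice of meridian slope on $T^2$.
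\end{thm}

\begin{rem}
Nothing is lost by considering only gradient solitons. Proposition \ref{GradientProp} shows, in every dimension, that an expanding soliton asymptotic to a smooth cone is gradient. For smooth cones this answers a question in \cite[Section 1.3]{BC}.
\end{rem}

\begin{rem}
Linear stability was known for expanders with positive curvature operator \cite{Der} and for K\"ahler expanders \cite{LT}. Deruelle--Ozuch--Schulze \cite{DOS} use unstable expanders to construct flows out of cones that are not self-similar. Theorem \ref{StableThm} rules out this mechanism in dimension three, but we do not prove uniqueness among all Ricci flows.
\end{rem}

\section{Notation and background}
\subsection{Basic identities}
The action of the curvature on symmetric two-tensors is normalized by $\Rm(g)=\Ric$. We write
$$
H=\nabla^2f,\quad u=\Delta f,\quad d\mu=e^fdV,\quad \Delta_f=\Delta+\nabla_{\nabla f},\quad L=\Delta_f+2\Rm,
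$$
and let $Q[k]=-\int\langle Lk,k\rangle\,d\mu$ be the left side of the inequality in Theorem \ref{StableThm}. The \emph{index} is the largest dimension of a space of compactly supported tensors on which $Q$ is negative definite. \emph{Hyperbolic} means of constant curvature $-\frac14$.

After adding a constant to $f$, which we always do, the standard soliton identities read
\begin{equation}\label{BasicEqn}
f=u+|\nabla f|^2=\Delta_ff \quad\mbox{and}\quad \Delta_fu=u-2|H|^2.
\end{equation}
Every expander has $u\geq0$ \cite{PRS}. Hence $|\nabla f|^2\leq f$ and $f$ is subharmonic. By the strong maximum principle, either $u>0$, or $H\equiv0$ and $f\equiv0$. For a vector field $Y$,
\begin{equation}\label{VectorEqn}
\Delta_fY-\tfrac12Y=\Delta Y+\Ric(Y)+[\nabla f,Y],
\end{equation}
and when this vanishes $L(\Lie_Yg)=0$; see \cite{Bre,Cho}.

\subsection{Function spaces}\label{SpaceSec}
Suppose that $g$ is complete, that $f\geq0$ and $|\nabla f|^2\leq C(1+f)$, and that $\Rm$ and $H$ are bounded together with all their derivatives. By Shi's estimates this holds on every expander of bounded curvature. Fix $\alpha\in(0,1)$ and let
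$$
\rho=(f+2)^{1/2}\quad\mbox{and}\quad\Vert k\Vert^{(d)}_{j,\alpha}=\Vert\rho^dk\Vert_{C^{j,\alpha}},
$$
where H\"older norms are measured after pulling back by exponential maps. The corresponding space is $C^{j,\alpha}_d$, and $d$ is omitted when it is zero.

If $\Delta_fk=w$, then $\Phi_{-t}^*k$ solves an inhomogeneous heat equation with bounded coefficients for the metrics $\Phi_{-t}^*g$, $-1\leq t\leq0$. In this time $\rho$ changes by a bounded factor. The interior parabolic Schauder estimates, in the form that requires H\"older continuity only in space \cite{Bra}, therefore give
\begin{equation}\label{SchauderEqn}
\Vert k\Vert^{(d)}_{j+2,\alpha}\leq C\big(\Vert\Delta_fk\Vert^{(d)}_{j,\alpha}+\sup\rho^d|k|\big).
\end{equation}
If the injectivity radius is bounded below, the parabolic local maximum principle likewise gives
\begin{equation}\label{SupEqn}
\sup|k|\leq C\big(\sup|Lk|+\Vert k\Vert_{L^2(\mu)}\big).
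\end{equation}
Integrating $\Div(|k|^2e^f\nabla f)$ yields, for compactly supported $k$,
\begin{equation}\label{HardyEqn}
\int|\nabla f|^2|k|^2\,d\mu\leq C\int\left(|\nabla k|^2+|k|^2\right)d\mu.
\end{equation}
On an expander of bounded curvature, \eqref{BasicEqn} gives $\Delta_f\rho^{-1}\leq0$. By the maximum principle and \eqref{SchauderEqn}, the equation $\Delta_fY-\frac12Y=w$ then has a unique bounded solution, and
\begin{equation}\label{VectorEst}
\Vert Y\Vert^{(d)}_{j+2,\alpha}\leq C\Vert w\Vert^{(d)}_{j,\alpha}\quad\mbox{for }d=0,1.
\end{equation}
All these constants depend only on the order $j$ and the bounds assumed.

\subsection{Conical ends}
Let $(M,g,f)$ be an expander satisfying \eqref{ACEqn}. The flow of $\nabla f$ extends the coordinates near infinity to an embedding of $(0,\infty)\times\Sigma$ in $M$ on which $\nabla f=\frac12r\partial_r$. We call these the \emph{canonical coordinates}. An equivalence is the same thing as an isometry that matches them. Let $K_R=M\setminus\{r>R\}$, which is diffeomorphic to $X$.

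A family of closed Riemannian surfaces is \emph{bounded} if the injectivity radii are uniformly positive and the curvature and each of its derivatives is uniformly bounded. The family $\{\lambda^2\gamma\}_{\lambda\geq1}$ is an example.

\begin{lem}\label{EndLem}
For $\gamma$ in a bounded family there are uniform constants $R_0$ and $C_j$ so that every expander asymptotic to the cone over $\gamma$ satisfies, on $\{r\geq R_0\}$,
$$
|\nabla^j(g-g_\gamma)|\leq C_jr^{-2-j}\quad\mbox{and}\quad|f-\tfrac14r^2|\leq C_0.
$$
\end{lem}

\begin{proof}
In canonical coordinates $g(t)=t\delta_t^*g$, where $\delta_t(r,x)=(r/\sqrt t,x)$. This flow is complete, has bounded curvature for $t\geq t_0>0$, and converges locally smoothly to $g_\gamma$ as $t\to0$. By the pseudolocality theorem of Perelman and Lu \cite{Lu}, for such a flow a curvature bound and a lower volume bound on a ball at the initial time give a curvature bound on a smaller ball for a definite time. Apply this near $\{r=1\}$, starting from times $t_0\to0$. Shi's estimates with initial bounds \cite[Theorem 3.29]{MT} then give $|\nabla^j(g(t)-g_\gamma)|\leq C_jt$ on $\{r=1\}$ for $t\leq R_0^{-2}$. Rescaling proves the first estimate, and the second follows from \eqref{BasicEqn}.
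\end{proof}

\begin{lem}\label{DecayLem}
On a conical end let $P=a^{ij}\nabla_i\nabla_j+\frac12r\partial_r+c$, where $a\to g_\gamma^{-1}$ and $c\to0$ at infinity. Suppose $v\geq0$ is $O(r^{-\delta})$ for some $\delta>0$ and $Pv\geq0$ wherever $v>0$. Then $v=O(e^{-\beta r^2})$ for all $\beta<\frac14$.
\end{lem}

\begin{proof}
For $0<\beta<\frac14$, both $Pe^{-\beta r^2}=(4\beta^2-\beta+o(1))r^2e^{-\beta r^2}$ and $Pr^{-\delta/2}=(-\frac\delta4+o(1))r^{-\delta/2}$ are negative for large $r$. Apply the maximum principle to $v/(Ae^{-\beta r^2}+\epsilon r^{-\delta/2})$ with $A$ large, and let $\epsilon\to0$.
\end{proof}

\subsection{The DeTurck gauge}
A pair $(g',V')$ is a \emph{soliton} if $2\Ric(g')+g'=\Lie_{V'}g'$. Given $(g,f)$ and $g'=g+k$, let $D(k)^l=g'^{ij}(\Gamma(g')-\Gamma(g))^l_{ij}$ and $E=2H-2\Ric-g$. The usual computation shows that $(g+k,\nabla f+D(k))$ is a soliton if and only if
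\begin{equation}\label{DeTurckEqn}
Lk+\mathcal N(k)+E+\tfrac12(Ek+kE)=0,
\end{equation}
where, for $|k|\leq\frac12$,
$$
\mathcal N(k)=(g'^{ij}-g^{ij})\nabla_i\nabla_jk+O(|\nabla k|^2+|\Rm||k|^2).
$$
The unbounded field $\nabla f$ does not appear in $\mathcal N$. We may also write
\begin{equation}\label{DivFormEqn}
\mathcal N(k)=\Div\mathcal A+\mathcal B,\quad|\mathcal A|\leq C|k||\nabla k|,\quad|\mathcal B|\leq C(|\nabla k|^2+|k|^2),
\end{equation}
where $\mathcal A$ and $\mathcal B$ depend smoothly on $(k,\nabla k)$.

\subsection{Three-manifolds and trees}
We use the following three theorems. Cyclic groups are allowed to be trivial.

\begin{thm}[Thurston; see \cite{Kap}]\label{ThurstonThm}
The interior of an admissible manifold carries a convex cocompact hyperbolic metric.
\end{thm}

\begin{thm}[{Marden \cite[Theorem 8.1]{Mar}}]\label{MardenThm}
If a homeomorphism between the compactifications of two convex cocompact hyperbolic three-manifolds is conformal on the boundary, then it has the same boundary values as an isometry.
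\end{thm}

For the ball and the solid torus this just says that conformal automorphisms of $S^2$ and of $\mathbb C^*$ are M\"obius.

\begin{thm}[{Rips; see \cite[Theorems 9.5 and 9.6]{BF}}]\label{RipsThm}
Let a torsion-free word hyperbolic group $G$ act on an $\Real$-tree with cyclic arc stabilizers and no global fixed point. Let $G_1,\dots,G_l$ be finitely generated subgroups, each fixing a point. Then $G$ acts on a simplicial tree, without inversions or a global fixed point, so that the edge stabilizers are cyclic and each $G_j$ fixes a vertex.
\end{thm}

Suppose $X$ is admissible and the fundamental group of some component of $\Sigma$ has cyclic image in $\pi_1(X)$. Compressing this component by the loop theorem shows that $X$ is a ball or a solid torus. In particular, the boundary of an admissible manifold has a metric of constant curvature $\kappa\in\{-1,0,1\}$, with the same $\kappa$ on all components.

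\section{A conformal metric of negative curvature}
Let $\hat g=e^{2f}g$. In the physics literature this change of metric is called passing to the Einstein frame.

\begin{lem}\label{ConformalLem}
On a three-dimensional expander, $\hat g$ is complete and the sectional curvature of the plane with $g$-unit normal $\nu$ is
\begin{equation}\label{CurvEqn}
\hat K=-e^{-2f}\left(\tfrac14+\tfrac12u+(\partial_\nu f)^2\right)\in\left[-\tfrac12,-\tfrac14e^{-2f}\right].
\end{equation}
On $\{f\leq A\}$, the curvature of $g$, the function $f$, and each of their derivatives are bounded in terms of $A$.
\end{lem}

\begin{proof}
Completeness holds as $f\geq0$. In dimension three the $g$-curvature of the plane is $K=\frac12R-\Ric(\nu,\nu)=\frac12u-\frac14-H(\nu,\nu)$. Substituting this in
$$
e^{2f}\hat K=K-\left(u-H(\nu,\nu)\right)-(\partial_\nu f)^2
$$
gives the formula, and \eqref{BasicEqn} gives the bounds. Hence the universal cover of $(M,\hat g)$ is a Hadamard manifold of bounded curvature and has harmonic charts of a uniform size. Moreover, $|df|_{\hat g}\leq1$ and
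$$
\Ric(\hat g)=df\otimes df-(f+\tfrac12)e^{-2f}\hat g,\qquad\Delta_{\hat g}f=fe^{-2f}.
$$
Elliptic regularity for this system proves the last claim.
\end{proof}

\begin{cor}\label{UniformCor}
In Lemma \ref{EndLem}, after increasing $R_0$, the boundary of $K_{R_0}$ is strictly $\hat g$-convex, $f\leq C$ on $K_{R_0}$, and $|\Rm|\leq C\rho^{-2}$ on $M$, with $C$ uniform. If $\mathcal E(X)$ is non-empty, then $X$ is admissible and $\pi_1(X)$ is torsion-free and word hyperbolic.
\end{cor}

\begin{proof}
Convexity follows from Lemma \ref{EndLem}. The bound on $f$ holds as $f$ is subharmonic, and Lemmas \ref{EndLem} and \ref{ConformalLem} then bound the curvature. The universal cover of $M$ is $\Real^3$, so $X$ is irreducible. Finally, $\pi_1(X)$ acts freely and cocompactly on the universal cover of $K_{R_0}$, which is $\mathrm{CAT}(-c)$ for some $c>0$.
\end{proof}

It remains to bound the diameter of the core. We use the degeneration method of Morgan--Shalen, Bestvina and Paulin \cite{MS,Bes,Pau}.

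\begin{prop}\label{DiamProp}
Let $(M,g_i,f_i)$ represent elements of $\mathcal E(X)$. Let $\Theta_i\colon X\to M$ be embeddings whose images $K_i$ have $\hat g_i$-convex boundary and have collars as their complements. If $f_i|_{K_i}$ is uniformly bounded and $\Theta_i|_\Sigma$ is uniformly Lipschitz, then the diameters of the $K_i$ are uniformly bounded.
\end{prop}

\begin{proof}
We use the metrics $\hat g_i$ and pass to subsequences freely. Through $\Theta_i$, the group $G=\pi_1(X)$ acts on the universal cover $\tilde K_i$. This is a convex subset of a Hadamard manifold with curvature at least $-\frac12$, and it is $\mathrm{CAT}(-c)$ with $c>0$ uniform. We first observe the following.
\begin{enumerate}
\item[$(*)$] If each element of a subgroup $G'$ moves both endpoints of a segment of length $\ell_i\to\infty$ by $o(\ell_i)$, then $G'$ is cyclic.
\end{enumerate}
Indeed, on the middle third of the segment each element acts as a translation up to an error $o(1)$. So each element of $[G',G']$ moves the midpoint by $o(1)$. By the Margulis lemma \cite{BGS}, any finitely many of them generate a virtually nilpotent, hence cyclic, subgroup of $G$. Thus $G'$ is solvable, and so it is cyclic.

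For each component of $\Sigma$ choose a component of its preimage in $\tilde X$, with stabilizer $G_j$, and a point $y_j$ on it. Each element of $G_j$ moves $y_{j,i}=\tilde\Theta_i(y_j)$ by a bounded amount. We claim there are points $x_i\in\tilde K_i$, at bounded distance from all the $y_{j,i}$, that each element of $G$ moves by a bounded amount. If $X$ is a ball or a solid torus, take $x_i=y_{1,i}$. Otherwise no $G_j$ is cyclic. Let $x_i$ minimize the largest displacement, $d_i$, of a fixed finite generating set of $G$.

Suppose $d_i\to\infty$. After rescaling by $d_i^{-1}$, the actions converge to an action on an $\Real$-tree with no global fixed point \cite{Bes,Pau}. Its arc stabilizers are cyclic by $(*)$. The elements of $G_j$ have bounded translation length in $\tilde K_i$, so they are elliptic in the limit. As $G_j$ is finitely generated, it fixes a point. Let $T$ be the simplicial tree given by Theorem \ref{RipsThm}, and choose an equivariant map $\tilde X\to T$ that sends each boundary component to a vertex and is transverse to the midpoints of the edges. The preimage of these midpoints descends to a closed two-sided surface in $X$. By Stallings' compression argument and irreducibility, the map may be changed away from the boundary so that the components of this surface are $\pi_1$-injective and are not spheres. The surface is non-empty as $G$ fixes no vertex. Thus a closed surface group embeds in a cyclic edge stabilizer, which is absurd. Hence $d_i$ is bounded. Applying $(*)$ to $G_j$ and the segment from $x_i$ to $y_{j,i}$ now proves the claim.

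Triangulate $X$. Define an equivariant map $\tilde X\to\tilde K_i$ that agrees with $\tilde\Theta_i$ on the boundary, sends a fixed lift of each interior vertex to $x_i$, and is extended over the remaining simplices by geodesic coning. Balls are convex, so each simplex is mapped within a bounded distance of $x_i$. The induced map $X\to K_i$ is a diffeomorphism on the boundary. It therefore has degree one and is onto, which proves the bound.
\end{proof}

\section{Index and nullity}
The proof of Theorem \ref{StableThm} combines a twisted form of Koiso's Bochner formula \cite{Koi} with a Hardy inequality whose weight is $u=R+\frac32$. The use of the scalar curvature as a weight in dimension three goes back to Anderson--Chow \cite{AC}.

\begin{proof}[Proof of Theorem \ref{StableThm}]
All integrals are with respect to $\mu$. Let
$$
\tau=\tr k,\qquad p=\nabla\tau+\tau\nabla f,\qquad q=\Div k+k(\nabla f).
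$$
Integrating by parts twice and using $H-\Ric=\frac12g$ gives
$$
\int\nabla_lk_{ij}\nabla_ik_{lj}=\int\left(|q|^2+\langle\Rm(k),k\rangle+\tfrac12|k|^2\right).
$$
One integration by parts gives
$$
\int f_lk_{ij}\nabla_ik_{lj}=-\int\left(\langle q,k(\nabla f)\rangle+\langle H,k^2\rangle\right).
$$
Set $S_{lij}=\nabla_lk_{ij}+f_lk_{ij}$. These two identities, and one more integration by parts, show that
\begin{align*}
\int S_{lij}S_{ilj}&=\int\left(|\Div k|^2+\langle\Rm(k),k\rangle+\tfrac12|k|^2-2\langle H,k^2\rangle\right),\\
\int|S|^2&=\int\left(|\nabla k|^2-u|k|^2\right).
\end{align*}
In dimension three the curvature is determined by $\Ric=H-\frac12g$, and
$$
\langle\Rm(k),k\rangle=2\tau\langle H,k\rangle-2\langle H,k^2\rangle+\left(\tfrac u2+\tfrac14\right)(|k|^2-\tau^2).
$$
Let $T_{lij}=S_{lij}-S_{ilj}$, so that $\frac12|T|^2=|S|^2-S_{lij}S_{ilj}$. The terms $\langle H,k^2\rangle$ cancel and we obtain
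\begin{equation}\label{BochnerEqn}
Q[k]=\int\left(\tfrac12|T|^2+|\Div k|^2+\left(\tfrac u2+\tfrac14\right)(|k|^2+\tau^2)-2\tau\langle H,k\rangle\right).
\end{equation}

The trace $t_l=T_{lii}$ equals $p_l-q_l$. The pure trace part of $T$ is $\frac12(t_lg_{ij}-t_ig_{lj})$, whose squared norm is $|t|^2$. Hence $|T|^2\geq|p-q|^2$. Integration by parts also gives
$$
-\int\tau\langle H,k\rangle=\int\left(\langle p,q\rangle-\langle\Div k,\nabla\tau\rangle\right),\qquad\int|p|^2=\int\left(|\nabla\tau|^2-u\tau^2\right).
$$
Apply the first of these to one of the two copies of $\tau\langle H,k\rangle$ in \eqref{BochnerEqn}. As
$$
\tfrac12|p-q|^2+\langle p,q\rangle\geq\tfrac12|p|^2\quad\mbox{and}\quad|\Div k|^2-\langle\Div k,\nabla\tau\rangle\geq-\tfrac14|\nabla\tau|^2,
$$
it follows that
$$
Q[k]\geq\int\left(\tfrac14|\nabla\tau|^2+\tfrac u2|k|^2-\tau\langle H,k\rangle+\tfrac14|k|^2+\tfrac14\tau^2\right).
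$$
This proves the theorem when $H\equiv0$. Otherwise $u>0$, and expanding $\int u^2|\nabla(\tau/u)|^2\geq0$ and using \eqref{BasicEqn} gives
$$
\int|\nabla\tau|^2\geq-\int\frac{\Delta_fu}{u}\tau^2=\int\Big(\frac{2|H|^2}{u}-1\Big)\tau^2.
$$
Therefore,
$$
Q[k]\geq\int\Big(\frac1{2u}|uk-\tau H|^2+\frac14|k|^2\Big).
$$
This completes the proof.
\end{proof}

We next bound a Jacobi field by its values at infinity. It will be important that the constant does not depend on the area of the link.

\begin{prop}\label{JacobiProp}
Let $(M,g,f)$ be asymptotic to the cone over a member $\gamma$ of a bounded family. Suppose $Lh=0$ and $|h|(r,\cdot)\to h_\infty$ uniformly on $\Sigma$ as $r\to\infty$. For each $A$ there is a uniform $C(A)$ so that
$$
\int_{\{f\leq A\}}|h|^2\,d\mu\leq C(A)\int_\Sigma h_\infty^2\,dV_\gamma.
$$
In particular, $h=0$ if $h$ tends to zero at infinity.
\end{prop}

\begin{proof}
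Write $I(A)$ for the integral on the left and $I_\infty$ for the one on the right. By Corollary \ref{UniformCor}, $u=\frac32+O(\rho^{-2})$ and $P|h|^2\geq0$, where $P=\Delta_f+C\rho^{-2}$. Using \eqref{BasicEqn}, one finds a uniform $A_0$ so that, on $\{f\geq A_0\}$,
$$
P\rho^{-2}\leq-\tfrac12\rho^{-2},\qquad P\big(e^{-f}(f^{-3/2}-f^{-2})\big)=e^{-f}\big(-\tfrac12f^{-2}+O(f^{-5/2})\big)\leq0.
$$
For $A>A_0$ large, let $\varphi=\rho^{-2}$ on $\{f\leq A\}$, and continue $\varphi$ continuously by a multiple of $e^{-f}(f^{-3/2}-f^{-2})$. Its derivative jumps down along $\{f=A\}$, so the singular part of $P\varphi$ is non-positive. Integrate $P|h|^2\geq0$ against $\varphi\,\eta(f/T)\,d\mu$, with $\eta$ a standard cutoff, and move $P$ to the test function. The terms with derivatives of $\eta$ are at most $C(A)T^{-3/2}\int_{\{T\leq f\leq2T\}}|h|^2dV$. Letting $T\to\infty$ gives
\begin{equation}\label{OuterEqn}
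I(A)\leq CA\,I(A_0)+C(A)I_\infty,
\end{equation}
where the first constant is independent of $A$.

Now let $b=e^{-\sqrt A/2}$ and $\psi=(e^{-\sqrt f/2}-b)_+$. As $|\nabla\sqrt f|\leq\frac12$, one has $|\nabla\psi|^2\leq\frac18(\psi^2+b^2)$. Since $Q[\psi h]=\int|\nabla\psi|^2|h|^2d\mu$, Theorem \ref{StableThm} gives $\int\psi^2|h|^2d\mu\leq b^2I(A)$. Thus $I(A_0)\leq Ce^{-\sqrt A}I(A)$ for large $A$, and the first term on the right of \eqref{OuterEqn} can be absorbed.
\end{proof}

\section{The degree}
In this section we show that the number of points in $\Pi^{-1}(\gamma)$ is finite and independent of $\gamma$. The gauge and the use of the implicit function theorem follow \cite{Der,BC}. However, we need a uniqueness statement whose constant depends only on a curvature bound.

Say that $(g',V')$ is \emph{$\delta$-close} to an expander $(g,f)$ if $g'-g$ and $V'-\nabla f$ are $O(\rho^{-1})$ together with each of their derivatives, and
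$$
\Vert g'-g\Vert_{C^4}+\Vert V'-\nabla f\Vert_{C^3}\leq\delta.
$$

\begin{lem}\label{GaugeLem}
Let $(M,g,f)$ be a three-dimensional expander with $|\Rm|\leq\Lambda$. There are $\epsilon_0,C>0$, depending only on $\Lambda$, with the following property. If $(g',V')$ is $\delta$-close to $(g,f)$ and $\delta\leq\epsilon_0$, then there is a diffeomorphism $\phi=\exp Y$ so that, with $k=\phi_*g'-g$:
\begin{enumerate}
\item $\phi_*V'=\nabla f+D(k)$ and $\Vert Y\Vert_{3,\alpha}+\Vert k\Vert_{2,\alpha}\leq C\delta$.
\item $Y$ and $\nabla_{\nabla f}Y$ are $O(\rho^{-1})$ together with each of their derivatives.
\item If $(\phi_*g',\phi_*V')$ is a soliton on an open set $U$, then every Lipschitz function $\psi$ with compact support in $U$ satisfies
\begin{equation}\label{EnergyEqn}
\int\psi^2|k|^2\,d\mu\leq5\int|\nabla\psi|^2|k|^2\,d\mu.
\end{equation}
Moreover, $k\in L^2(\mu)$ on any conical end contained in $U$.
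\end{enumerate}
\end{lem}

\begin{proof}
The gauge condition is the equation $\Delta_{g',g}\phi+d\phi(V')-\nabla f\circ\phi=0$, where the first term is the tension field. Along the geodesic $c(t)=\exp(tY)$, the field $\nabla f$ solves the Jacobi equation up to the error $(\Lie_{\nabla f}\nabla)(\dot c,\dot c)$. The tensor $\Lie_{\nabla f}\nabla$ is linear in $\nabla H$, so it is bounded with all derivatives. Hence, although $\nabla f$ is unbounded,
$$
d\phi(\nabla f)-\nabla f\circ\phi=(d\exp)_Y\left([\nabla f,Y]+O(|Y|^2)\right)
$$
with uniform constants. After applying $(d\exp)_Y^{-1}$ and using \eqref{VectorEqn}, the equation becomes $\Delta_fY-\frac12Y=\mathcal F(Y)$. Here $\mathcal F$ is a quasilinear second order operator with uniformly bounded coefficients. Each of its terms is either at least quadratic in $(Y,\nabla Y,\nabla^2Y)$ or contains a factor $g'-g$, $\nabla g'$ or $V'-\nabla f$. By \eqref{VectorEst} with $d=0$, Picard iteration converges to a solution with $\Vert Y\Vert_{3,\alpha}\leq C\delta$. Along the iteration $\Vert\mathcal F(Y)\Vert^{(1)}_{1,\alpha}\leq C(g',V')+C\delta\Vert Y\Vert^{(1)}_{3,\alpha}$, so \eqref{VectorEst} with $d=1$ bounds the iterates in $C^{3,\alpha}_1$. The higher Schauder estimates and the equation complete the proof of (1) and (2).

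On $U$ one has $Lk+\mathcal N(k)=0$. Pair this with $\psi^2k\,d\mu$ and use \eqref{DivFormEqn}. The term with $\nabla f$ that arises from integrating $\Div\mathcal A$ by parts is controlled by \eqref{HardyEqn}. This gives
$$
Q[\psi k]\leq(1+C\delta)\int|\nabla\psi|^2|k|^2d\mu+C\delta\int\left(|\nabla(\psi k)|^2+\psi^2|k|^2\right)d\mu.
$$
By Theorem \ref{StableThm} and the curvature bound, the last integral is at most $CQ[\psi k]$. For small $\epsilon_0$, another use of Theorem \ref{StableThm} gives \eqref{EnergyEqn}. Finally, let $v=|k|^{3/2}$. Wherever $v>0$, Kato's inequality gives
$$
g'^{ij}\nabla_i\nabla_jv+\nabla_{\nabla f}v\geq\tfrac32|k|^{-1/2}\left(\left(\tfrac12-C|k|\right)|\nabla k|^2-C|\Rm||k|^2\right)\geq-C|\Rm|v,
$$
where now $g'=g+k$. By Lemma \ref{DecayLem}, $|k|^2=O(e^{-\beta r^2})$ for all $\beta<\frac13$, and so $k\in L^2(\mu)$ on the end.
\end{proof}

\begin{cor}\label{GapCor}
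Let $(g,f)$ and $(g',f')$ represent elements of $\Pi^{-1}(\gamma)$, with $|\Rm_g|\leq\Lambda$. If $(g',\nabla f')$ is $\epsilon_0(\Lambda)$-close to $(g,f)$, then they are equivalent.
\end{cor}

\begin{proof}
In Lemma \ref{GaugeLem}, $k\in L^2(\mu)$, and letting $\psi\to1$ in \eqref{EnergyEqn} gives $k=0$. So $\phi$ is an isometry that takes $\nabla f'$ to $\nabla f$. Near infinity it commutes with the dilations and moves points a bounded distance, and hence it is the identity there.
\end{proof}

Solving \eqref{DeTurckEqn} produces solitons that are not obviously gradient. The next result holds in all dimensions.

\begin{prop}\label{GradientProp}
Let $(g,V)$ be a soliton on the interior of a compact manifold with boundary that satisfies \eqref{ACEqn} with $V$ in place of $\nabla f$. Then $V=\nabla F$, where $F=\Div V+|V|^2$.
\end{prop}

\begin{proof}
Let $\xi=V^\flat$, $\omega=d\xi$ and $\Delta_H=-dd^*-d^*d$. The Bianchi identity gives $\Delta V+\Ric(V)=0$, so $\Delta_H\xi=-2\Ric(V)$. Also, $\Lie_V\xi=2\Ric(V)+\xi$. Thus $\Delta_H\xi+\Lie_V\xi=\xi$. By Cartan's formula this says that
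$$
\eta:=\xi-dF=-d^*\omega+i_V\omega.
$$
Differentiating gives $\Delta_H\omega+\Lie_V\omega=\omega$. By \eqref{ACEqn}, each of $\omega$, $\Rm$ and $\nabla V-\frac12\mathrm{Id}$ is $O(r^{-2})$, and so $|\Delta\omega+\nabla_V\omega|\leq Cr^{-2}|\omega|$. By Lemma \ref{DecayLem} and interpolation, $\omega$, $\nabla\omega$ and $\eta$ are $O(e^{-\beta r^2})$ for all $\beta<\frac14$. As $F=\frac14r^2+O(1)$ and $d\eta=\omega$, we may integrate by parts to obtain
$$
\int|\omega|^2e^F=\int\langle\eta,d^*\omega-i_{\nabla F}\omega\rangle e^F=\int\langle\eta,-\eta+i_{\eta^\sharp}\omega\rangle e^F=-\int|\eta|^2e^F.
$$
The last step uses that $\omega$ is antisymmetric. Hence $\eta=0$.
\end{proof}

\begin{lem}\label{NormalLem}
Let $(g,f)$ satisfy \eqref{ACEqn}, and satisfy \eqref{SolEqn} outside a compact set. Let $k\in C^{2,\alpha}$ be a small solution of \eqref{DeTurckEqn}. Suppose $k-r^2(\gamma'-\gamma)$ and its first two derivatives are $O(r^{-2})$, where $\gamma'\in\mathrm{Met}(\Sigma)$. Then $g+k$ is isometric to an element of $\Pi^{-1}(\gamma')$. If $|D(k)|\leq\delta/r$ with $\delta\leq1$, then, outside a compact set depending only on $(g,f)$, its canonical coordinates are within distance $C\delta/r$ of those of $g$.
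\end{lem}

\begin{proof}
By elliptic regularity $k$ is smooth. Work on a compact subset of the cone and for small $t$. The metrics $G(t)=t\delta_t^*(g+k)$ solve the Ricci--DeTurck flow with background $t\delta_t^*g$, which is smooth up to $t=0$. By hypothesis, $G(t)-g_{\gamma'}$ is $O(t)$, its first derivatives are $O(t^{1/2})$, and its second derivatives are bounded. As the initial metric $g_{\gamma'}$ is smooth, parabolic Schauder theory shows that $G(t)$ and its DeTurck field $D_t=t^{-1}\delta_t^*D(k)$ are smooth up to $t=0$.

Solve $\partial_t\psi_t=-D_t\circ\psi_t$ with $\psi_0=\mathrm{Id}$. By scale invariance, $\psi=\psi_1$ is defined for large $r$ and $\psi_t=\delta_t^{-1}\psi\delta_t$. Differentiating at $t=1$ shows that $\psi$ takes $\frac12r\partial_r$ to $\nabla f+D(k)$. Moreover, $t\delta_t^*\psi^*(g+k)=\psi_t^*G(t)$ is smooth up to $t=0$, which gives \eqref{ACEqn}. Extend $\psi$ from a neighborhood of infinity to a diffeomorphism of $M$ and apply Proposition \ref{GradientProp}. The last claim follows by integrating the bound on $D_t$.
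\end{proof}

\begin{prop}\label{DegreeProp}
The cardinality $n(\gamma)$ of $\Pi^{-1}(\gamma)$ is finite and independent of $\gamma$.
\end{prop}

\begin{proof}
Let $\gamma_i\to\gamma$ smoothly and take elements of $\Pi^{-1}(\gamma_i)$. By Corollary \ref{UniformCor} and Proposition \ref{DiamProp}, their cores $K_{R_0}$ have bounded diameter. By Lemmas \ref{EndLem} and \ref{ConformalLem}, a subsequence converges in the smooth Cheeger--Gromov sense, along with the potentials and the canonical coordinates. The approximating diffeomorphisms may be taken to match the canonical coordinates on $\{r\geq R_0+1\}$. Thus, suitable representatives converge locally smoothly on $M$ to an element of $\Pi^{-1}(\gamma)$, and satisfy \eqref{ACEqn} uniformly on a fixed end. If two such sequences have equivalent limits, we may choose representatives with the same limit. These are $\epsilon_0$-close for large $i$, and so they are equivalent by Corollary \ref{GapCor}. This shows that $n(\gamma)<\infty$ and $\limsup n(\gamma_i)\leq n(\gamma)$.

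Next, fix $(g,f)$ in $\Pi^{-1}(\gamma)$ and let $\mathcal D=\{k\in C^{2,\alpha}_2\colon\Delta_fk\in C^{0,\alpha}_2\}$ with the graph norm. Choose $\chi\geq0$ with compact support so that $(\Delta_f-\chi)\rho^{-2}\leq-\frac12\rho^{-2}$. Solving Dirichlet problems with this barrier and using \eqref{SchauderEqn} shows that $\Delta_f-\chi\colon\mathcal D\to C^{0,\alpha}_2$ is an isomorphism. As the curvature decays, $L$ differs from it by a compact operator. By Proposition \ref{JacobiProp}, $L$ is injective, so it is an isomorphism too.

Let $h_i$ be $r^2(\gamma_i-\gamma)$ multiplied by a fixed cutoff supported in the end. As $\Lie_{\nabla f}h_i=h_i$ near infinity, $Lh_i\to0$ in $C^{0,\alpha}_2$. The expression $L(h_i+k)+\mathcal N(h_i+k)\in C^{0,\alpha}_2$ depends smoothly on $(\gamma_i,k)\in C^3\times\mathcal D$. So the implicit function theorem gives $k_i\to0$ in $\mathcal D$ for which $h_i+k_i$ solves \eqref{DeTurckEqn}, and Lemma \ref{NormalLem} gives elements of $\Pi^{-1}(\gamma_i)$. Suppose the elements obtained in this way from $g$ and from $g'$ are equivalent for infinitely many $i$. By the last claim of Lemma \ref{NormalLem} and the Arzel\`a--Ascoli theorem, the isometries subconverge to an equivalence between $g$ and $g'$. Hence $\liminf n(\gamma_i)\geq n(\gamma)$. As $\mathrm{Met}(\Sigma)$ is convex, $n$ is constant.
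\end{proof}

We denote this number by $\deg(X)$. By Theorem \ref{StableThm} it agrees with the signed count \eqref{DegEqn}.

\section{Model ends}\label{ModelSec}
From now on $X$ is admissible and $\gamma$ has constant curvature $\kappa\in\{-1,0,1\}$. The metric
$$
m_0=ds^2+a_0(s)^2\gamma,\qquad a_0(s)=e^{s/2}-\kappa e^{-s/2},
$$
is hyperbolic. The following is proved in Appendix \ref{ODEApp}.

\begin{lem}\label{ModelLem}
For small $\epsilon>0$ there is an expander $m_\epsilon=ds^2+a_\epsilon(s)^2\gamma$ with potential $f_\epsilon(s)$, defined on $\Real\times\Sigma$ if $\kappa\leq0$ and on $\Real^3$ if $\kappa=1$, so that:
\begin{enumerate}
\item Its sectional curvatures lie in $[-\frac12,0]$. On $\{s\geq1\}$, the functions $a_\epsilon$ and $f_\epsilon$ are increasing and $a_\epsilon'/a_\epsilon$ is uniformly bounded.
\item As $s\to\infty$ it is asymptotic to the cone over $\lambda_\epsilon^2\gamma$, and $r$ is a function of $s$. If $\kappa=-1$, it is even in $s$.
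\item As $\epsilon\to0$, $\lambda_\epsilon\to\infty$ and $(a_\epsilon,f_\epsilon)\to(a_0,0)$ locally smoothly.
\end{enumerate}
When $\kappa=0$, the universal cover is the \emph{cusp soliton}. Up to isometry, this is the only expander $ds^2+a(s)^2g_{\Real^2}$ with $f'>0$ and $(a'/a,f')\to(\frac12,0)$ as $s\to-\infty$.
\end{lem}

\begin{prop}\label{ExistProp}
One has $\deg(X)\geq1$.
\end{prop}

\begin{proof}
Let $g_0$ be the metric given by Theorem \ref{ThurstonThm}, and choose $\gamma$ in the conformal class of its boundary. Near infinity, $g_0=ds^2+e^s\gamma((1+e^{-s}B)\,\cdot\,,(1+e^{-s}B)\,\cdot\,)$ for an endomorphism $B$ of $T\Sigma$ \cite{Eps}. Thus $g_0-m_0=O(e^{-s})$ with all derivatives. Let $\chi$ be a cutoff that is $1$ for $s\leq S$ and $0$ for $s\geq S+1$, and set
$$
g=\chi g_0+(1-\chi)m_\epsilon,\qquad f=(1-\chi)f_\epsilon.
$$
We take $S$ large and then $\epsilon$ small. The bounds of Section \ref{SpaceSec}, and a lower bound on the injectivity radius, hold uniformly. The error $E$ is $O(e^{-S})$ with all derivatives, and it is supported in $\{S\leq s\leq S+1\}$, which has volume $O(e^S)$. So it is $O(e^{-S/2})$ in $L^2(\mu)$.

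On $\{s\leq2S\}$ the pair $(g,f)$ is a small perturbation of $(g_0,0)$, and on $\{s\geq S+1\}$ it is the model. Choose $\psi_1,\psi_2$ supported in these two regions with $\psi_1^2+\psi_2^2=1$ and $|\nabla\psi_j|\leq C/S$. As
$$
Q[k]=\sum_{j=1}^2\Big(Q[\psi_jk]-\int|\nabla\psi_j|^2|k|^2d\mu\Big),
$$
Theorem \ref{StableThm} gives $Q[k]\geq\frac18\int|k|^2d\mu$ for large $S$.

Let $W=W^{1,2}(\mu)$. By the Lax--Milgram theorem, \eqref{SupEqn} and \eqref{SchauderEqn}, $L$ has a uniformly bounded inverse from $C^{0,\alpha}\cap W^*$ to $C^{2,\alpha}\cap W$. By \eqref{DivFormEqn} and \eqref{HardyEqn}, on the ball of radius $\delta$ in the latter space, $\mathcal N$ is a $C\delta$-Lipschitz map to the former. Hence, for large $S$, the contraction principle gives a small solution $k$ of \eqref{DeTurckEqn}. Interpolating between $L^2(\mu)$ and $C^{2,\alpha}$ shows that $k$ and its first two derivatives decay faster than any power of $r$. The result now follows from Lemma \ref{NormalLem}.
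\end{proof}

\section{Expanders asymptotic to wide cones}\label{WideSec}
Fix a sequence $\epsilon_i\to0$. Write $m_i$, $a_i$ and $\bar f_i$ for the corresponding models, and let $\gamma_i=\lambda_{\epsilon_i}^2\gamma$. Let $(g_i,f_i)$ be \emph{any} elements of $\Pi^{-1}(\gamma_i)$. Their curvatures are uniformly bounded by Corollary \ref{UniformCor}. We will show that $g_i$ is close to $m_i$ all the way down to a level $s$ that is independent of $i$.

For $\sigma\geq4$, a \emph{chart at level $\sigma$} is an embedding $\iota\colon[\sigma,\infty)\times\Sigma\to M$ that matches the canonical coordinates of $m_i$ and $g_i$ near infinity. Its \emph{error} is the function
$$
\sum_{j\leq4}|\nabla^j(\iota^*g_i-m_i)|+\sum_{j\leq3}|\nabla^j(\iota^*\nabla f_i-\nabla\bar f_i)|.
$$
The level $\sigma$ is \emph{good} if it has a chart with error at most $\epsilon_*$. Here $\epsilon_*$ is a small fixed multiple of the constant $\epsilon_0$ of the models.

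The first step extends approximate symmetries inward from infinity. This method is due to Brendle \cite{Bre} and was used for expanders by Chodosh \cite{Cho}. Here Proposition \ref{JacobiProp} and the parabolicity of the plane take the place of positive curvature.

\begin{lem}\label{CuspLem}
For large $i$ there are good levels $\sigma_i$ with $\bar f_i(\sigma_i)\to0$.
\end{lem}

\begin{proof}
Pick any $x_i\in\Sigma$ and use $\gamma_i$-normal coordinates $(x^1,x^2)$ centered there. A subsequence of $(M,g_i,f_i)$, based at $(2R_0,x_i)$, converges to an expander $(M_\infty,g,f)$ of bounded curvature. The canonical coordinates converge to an embedding of $(0,\infty)\times\Real^2$ on which the estimates of Lemma \ref{EndLem} hold. We show that the limit is the cusp soliton.

Let $Z_i=\eta_i\partial_{x^1}$, where $\eta_i$ is a logarithmic cutoff that is $1$ for $|x|\leq\ell_i$ and $0$ for $|x|\geq\ell_i^2$. If $\ell_i\to\infty$ slowly enough, then $Z_i$ is bounded with all derivatives and
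$$
\int_\Sigma|\Lie_{Z_i}\gamma_i|^2\,dV_{\gamma_i}\to0.
$$
Extend $Z_i$ so that it is independent of $r$, and cut it off to vanish on $K_{R_0}$. Near infinity it commutes with $\nabla f_i$, so by \eqref{VectorEqn}, $\Delta_{f_i}Z_i-\frac12Z_i$ is uniformly $O(\rho^{-1})$ with all derivatives. By \eqref{VectorEst} there is a $Y_i$ with $\Delta_{f_i}Y_i=\frac12Y_i$ so that $Y_i-Z_i$ satisfies the same bounds. Apply Proposition \ref{JacobiProp} to $h=\Lie_{Y_i}g_i$, for which $h_\infty=|\Lie_{Z_i}\gamma_i|$. It follows that $Y_i$ subconverges to a Killing field $Y$ on $M_\infty$. As $\Delta Y+\Ric(Y)=0$, \eqref{VectorEqn} gives $[\nabla f,Y]=0$. Thus $Y-\partial_{x^1}$ commutes with $r\partial_r$ and is bounded for large $r$, so it vanishes. In the same way $\partial_{x^2}$ extends to a Killing field, and the two extensions commute.

In dimension three a Killing field with a zero has a periodic flow. As $(0,\infty)\times\Real^2$ is embedded, no non-trivial combination of the two fields has a zero. They preserve $f$ by \eqref{BasicEqn}. Sweeping out a complete geodesic normal to the orbits, the metric pulls back to $ds^2+G(s)$ on $\Real\times\Real^2$, with $f=f(s)$ and the conical end at $s=\infty$. Let $A=\frac12G^{-1}G'$ and $w=f'$. The orbits are flat, so the Gauss equation for $\hat g$ and \eqref{CurvEqn} give
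\begin{equation}\label{GaussEqn}
\det(A+w)=\tfrac14+\tfrac12u+w^2.
\end{equation}
Hence $A+w$, which is positive definite for large $s$, is positive definite for all $s$. Wherever $w\leq0$, this gives $H+w^2g=w(A+w)\leq0$ on the orbit, and so $f=u+w^2$ is bounded at such points. It follows that $f$ and $w$ are bounded on $\{s\leq0\}$. Also, $A$ is bounded, since it solves a Riccati equation with bounded curvature on all of $\Real$. By \eqref{GaussEqn}, $A+w\geq c>0$ on $\{s\leq0\}$, and so $\det G\to0$ as $s\to-\infty$.

The tangential part of \eqref{SolEqn} is $A'+(\tr A+w)A=\frac12$. So $e^f\sqrt{\det G}$ times the trace-free part of $A$ is constant. Letting $s\to-\infty$ shows that it is zero. As $f''+(\tr A+w)f'=f>0$, the function $f$ has no local maximum. Thus $f$ has a limit as $s\to-\infty$. Its derivatives are bounded there, so they tend to zero, and the equation shows that the limit is $0$ and $w>0$. By \eqref{GaussEqn}, $A\to\frac12$. Lemma \ref{ModelLem} identifies the limit as the cusp soliton, and the asymptotics determine its canonical coordinates.

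The same argument applies to $m_i$ if $\kappa\neq0$, and there is nothing to prove if $\kappa=0$. As the $x_i$ were arbitrary, this and Lemma \ref{EndLem} show that, for each $r_0>0$, the error of the canonical chart tends to zero uniformly on $\{r\geq r_0\}$. Moreover, the value of $\bar f_i$ at $r=r_0$ converges to that of the cusp soliton. This is positive, so $\{r=r_0\}$ lies above level $4$ for large $i$, and it tends to zero with $r_0$. A diagonal argument completes the proof.
\end{proof}

\begin{lem}\label{ImproveLem}
There are $C,c>0$ so that, for large $i$, if $\sigma$ is good and $\bar f_i(\sigma)\leq1$, then there is a chart at level $\sigma+4$ with error at most $Ce^{-c(s-\sigma)}+1/i$.
\end{lem}

\begin{proof}
Let $\iota$ be a chart at level $\sigma$ with error at most $\epsilon_*$. On $\{\sigma\leq s\leq\sigma+1\}$, interpolate between the model and $(\iota^*g_i,\iota^*\nabla f_i)$. This gives a pair on the whole model that is $\epsilon_0$-close to it. Apply Lemma \ref{GaugeLem} on each component to obtain $\phi=\exp Y$ and $k$. The tensor $k$ solves \eqref{DeTurckEqn} on a neighborhood of $\{s\geq\sigma+2\}$ and lies in $L^2(\mu)$ there. So \eqref{EnergyEqn} holds for all bounded Lipschitz $\psi$ supported in this set.

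Given $(s_1,x_1)$ with $s_1\geq\sigma+4$, take
$$
\psi(s,x)=\zeta(s)\exp\left(\tfrac14\left(\min\{s,s_1\}-\sigma\right)-\tfrac14a_i(\sigma)\,d_\gamma(x,x_1)\right),
$$
where $\zeta$ increases from $0$ to $1$ on the strip $\{\sigma+2\leq s\leq\sigma+3\}$. Off the strip $|\nabla\psi|^2\leq\frac18\psi^2$, so this part of the right side of \eqref{EnergyEqn} can be absorbed. On the strip $\bar f_i$ is bounded, and $a_i(\sigma)\geq4$ for large $i$. Hence the strip contributes at most
$$
C\int_\Sigma e^{-a_i(\sigma)d_\gamma(x,x_1)/2}a_i(\sigma)^2\,dV_\gamma\leq C.
$$
Therefore, the integral of $|k|^2$ over the unit ball about $(s_1,x_1)$ is at most $Ce^{-(s_1-\sigma)/2}$.

As in Section \ref{SpaceSec}, \eqref{DeTurckEqn} becomes uniformly parabolic after pulling back by the flow of $\nabla\bar f_i$, and going back in time increases $s$. So interior estimates bound all derivatives of $k$ on $\{s\geq\sigma+3\}$. By interpolation, $\iota\circ\phi^{-1}$ has error at most $Ce^{-c(s-\sigma)}$ on $\{s\geq\sigma+4\}$. To make it canonical near infinity, replace $Y$ by $\eta(r/R)Y$ for a cutoff $\eta$. By Lemma \ref{GaugeLem}(2), the resulting error on $\{r\geq R/2\}$ is at most $1/i$ once $R$ is large.
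\end{proof}

Suppose $\sigma_i$ are good, $\bar f_i(\sigma_i)\to0$, and $\iota_i$ are the charts given by Lemma \ref{ImproveLem}. As $\bar f_i''\leq\bar f_i$ and $(\bar f_i')^2\leq\bar f_i$, one has $\bar f_i(\sigma_i+T)\to0$ for every $T$. By \eqref{BasicEqn}, the error of a chart controls $f_i\circ\iota_i-\bar f_i$ on this level. As $f_i$ is subharmonic, for each $T\geq4$,
\begin{equation}\label{SmallfEqn}
f_i\leq Ce^{-cT}+o(1)\quad\mbox{on }M\setminus\iota_i(\{s>\sigma_i+T\}).
\end{equation}
Consequently, any pointed limit of $(M,g_i,f_i)$ based on $\iota_i(\{s=\sigma_i+5\})$ has $f\equiv0$, and so it is hyperbolic.

\begin{prop}\label{GoodProp}
There is a level $\sigma$ that is good for all large $i$.
\end{prop}

\begin{proof}
If not, then by Lemma \ref{CuspLem} there are, along a subsequence, good levels $\sigma_i\to\infty$ so that $\bar f_i(\sigma_i)\to0$ and $\sigma_i-1$ is not good. Let $\iota_i$ be the charts given by Lemma \ref{ImproveLem}.

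Pick any $x_i\in\Sigma$ and take limits based at $(\sigma_i+5,x_i)$ and at its image. After shifting $s$ by $\sigma_i$, the models converge to $\Hyp=(\Real\times\Real^2,ds^2+e^sg_{\Real^2})$. The $\iota_i$ subconverge to an embedding $\iota$ of $\{s>4\}$ into a complete hyperbolic manifold $M_\infty$, with error at most $Ce^{-cs}$. By Lemma \ref{BoundaryLem}, a lift $\tilde\iota$ has injective conformal boundary values $\Real^2\to S^2$. These are the boundary values of a unique isometry $J$ of $\Hyp$, and, after decreasing $c$,
\begin{equation}\label{JEqn}
d(\tilde\iota,J)\leq Ce^{-cs}
\end{equation}
with uniform constants. In particular, the image of $\tilde\iota$ contains the complement of a horoball. Any two such complements meet, while distinct lifts of $\iota$ have disjoint images. Hence $M_\infty=\Hyp$.

The $x_i$ were arbitrary. So there are $R_i\to\infty$ and, for each $x\in\Sigma$, an embedding $J_{i,x}$ of the $R_i$-ball about $(\sigma_i,x)$ into $(M,g_i)$ that is isometric up to $o(1)$ and satisfies \eqref{JEqn} with $\iota_i$ up to $o(1)$. Here $o(1)$ is uniform in $x$. As $J$ is determined by \eqref{JEqn}, two of these maps with centers a bounded distance apart differ by $o(1)$ on bounded sets. By Remark \ref{PatchRem}, for each fixed $T$ they patch to a map of $\{\sigma_i-1\leq s\leq\sigma_i+T+2\}$ whose error is $o(1)$. Note that both vector fields tend to zero on this region. Patch this map with $\iota_i$ on $\{\sigma_i+T\leq s\leq\sigma_i+T+1\}$. If first $T$ and then $i$ is large, we obtain an immersion $\bar\iota_i$ of $\{s\geq\sigma_i-1\}$ with error at most $\epsilon_*$.

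Suppose $\bar\iota_i(z_i)=\bar\iota_i(z_i')$ with $z_i\neq z_i'$ for infinitely many $i$. As $\iota_i$ is a proper embedding, both points stay within bounded distance of the level $\sigma_i$. They cannot stay within bounded distance of each other, because on bounded sets $\bar\iota_i$ is $C^1$-close to an isometry of $\Hyp$. If they separate, then the limits of $\iota_i$ based at $z_i$ and at $z_i'$ have disjoint images in the same $\Hyp$, and each contains the complement of a horoball. This is impossible. So $\bar\iota_i$ is a chart and $\sigma_i-1$ is good, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{MainThm}}
\begin{proof}[Proof of Theorem \ref{MainThm}]
If $X$ is not admissible, then $\mathcal E(X)$ is empty by Corollary \ref{UniformCor}. If it is admissible, then by Propositions \ref{DegreeProp} and \ref{ExistProp} it remains to rule out $\deg(X)\geq2$. In that case there are inequivalent $(g_i,f_i)$ and $(g_i',f_i')$ in $\Pi^{-1}(\gamma_i)$ for each $i$, where $\gamma_i$ is as in Section \ref{WideSec}. By Proposition \ref{GoodProp} and Lemma \ref{ImproveLem}, they have charts $\iota_i$ and $\iota_i'$ at a fixed level, with errors at most $Ce^{-cs}+1/i$.

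For a large fixed $s_0$ and all large $i$, the surface $\iota_i(\{s=s_0\})$ is $\hat g_i$-convex. By \eqref{SmallfEqn} and Proposition \ref{DiamProp}, the region it encloses has bounded diameter. So a subsequence of $(M,g_i)$ converges to a complete hyperbolic manifold $M_\infty$, and the $\iota_i$ converge to an embedding $\iota$ of the end of $m_0$, with error $O(e^{-cs})$, whose image has precompact complement. The far level sets are convex, and so $M_\infty$ is convex cocompact.

By Lemma \ref{BoundaryLem}, $\iota$ extends to a local conformal diffeomorphism from $(\Sigma,\gamma)$ to the conformal boundary of $M_\infty$. This has degree one, as $\iota$ is a diffeomorphism onto a neighborhood of infinity, and so it is a diffeomorphism. By the smooth convergence of the cores, the compactification of $M_\infty$ is homeomorphic to $X$ by a map that induces the identity on $\Sigma$. The same statements hold for the limit $(M_\infty',\iota')$ of the second sequence. Therefore, Theorem \ref{MardenThm} gives an isometry $\Psi\colon M_\infty\to M_\infty'$ so that $\Psi\circ\iota$ and $\iota'$ have the same boundary values. By Lemma \ref{BoundaryLem}, after decreasing $c$,
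$$
d(\Psi\circ\iota,\iota')\leq Ce^{-cs}.
$$

Fix $T$ large. On $M\setminus\iota_i(\{s>T+2\})$, the isometry $\Psi$ and the Cheeger--Gromov diffeomorphisms give a map into $(M,g_i')$ that is isometric up to $o(1)$. The soliton vector fields tend to zero on this region and on its image. On $\iota_i(\{T\leq s\leq T+1\})$, this map is within $Ce^{-cT}+o(1)$ of $\iota_i'\circ\iota_i^{-1}$. Patch the two maps there. The result is a local diffeomorphism $\Psi_i\colon M\to M$ that is the identity near infinity, and so it is a diffeomorphism. The pair $(\Psi_i^*g_i',\Psi_i^*\nabla f_i')$ is $(Ce^{-cT}+o(1))$-close to $(g_i,f_i)$. The curvatures of the $g_i$ are uniformly bounded, so for $T$ and $i$ large Corollary \ref{GapCor} shows that the two expanders are equivalent. This contradiction proves that $\deg(X)=1$.
\end{proof}

\section{Proof of Theorem \ref{AppThm}}
\begin{proof}[Proof of Theorem \ref{AppThm}]
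Suppose the interior of a compact connected three-manifold with boundary $S^2$ or $T^2$ carries an asymptotically conical expander. If the manifold were not orientable, its orientation cover would be admissible and have two boundary components of genus at most one. This is impossible. So it is orientable and admissible, and hence it is a ball or a solid torus.

Every diffeomorphism of $S^2$ extends to the ball, and a diffeomorphism of $T^2$ extends to the solid torus exactly when it preserves the meridian slope. Thus, up to diffeomorphisms that are the identity on a collar, $S^2$ has one admissible filling and $T^2$ has one for each slope. Theorem \ref{MainThm} gives exactly one expander on each of these.

Finally, let $\theta$ be an isometry of $(S^2,\gamma)$, and extend it to a diffeomorphism of the ball that equals $\mathrm{Id}\times\theta$ near the boundary. The pullback of the expander is asymptotic to the same cone, so it is equivalent to the original one. Composing with this equivalence gives an isometry that extends $\theta$.
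\end{proof}

\appendix

\section{Warped product expanders}\label{ODEApp}
For $\kappa=1$ the models are Bryant's negatively curved expanders \cite{Bry}, and the cusp soliton was found by Ramos \cite{Ram}. We give one argument for all three values of $\kappa$.

\begin{proof}[Proof of Lemma \ref{ModelLem}]
For the metric $ds^2+a^2\gamma$, let $p=a'/a$, $w=f'$, $y=a''/a$ and $z=p^2-\kappa a^{-2}$. The radial and tangential sectional curvatures are $-y$ and $-z$. Equations \eqref{SolEqn} and \eqref{BasicEqn} become
\begin{equation}\label{ODEEqn}
w'=\tfrac12-2y,\qquad pw=\tfrac12-y-z,\qquad w'+2pw+w^2=f.
\end{equation}
Differentiating gives
\begin{equation}\label{yzEqn}
p'=y-p^2,\qquad y'=p(z-y)-wy,\qquad z'=2p(y-z).
\end{equation}
In each case we arrange that $f(0)=\epsilon$.

If $\kappa=-1$, take the even solution with $a(0)^2=4/(1+2\epsilon)$. Then $y(0)=\frac14-\frac\epsilon2$ and $z(0)=\frac14+\frac\epsilon2$. If $\kappa=1$, take the solution that is smooth at the origin, for which $y(0)=z(0)=\frac14-\frac\epsilon6$; see \cite{Bry}. If $\kappa=0$, then \eqref{ODEEqn} reduces to
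$$
p'=\tfrac12-2p^2-pw,\qquad w'=-\tfrac12+2p^2+2pw.
$$
The point $(\frac12,0)$ is a saddle with eigenvalues $\frac12(-1\pm\sqrt5)$. Exactly one branch of its unstable manifold has $w>0$. This defines the cusp soliton and proves its uniqueness. Along it $y,z\to\frac14$ and $f\to0$ as $s\to-\infty$. Translate $s$ so that $f(0)=\epsilon$, and let $a(0)=1$.

In all cases $p$, $w$, $y$ and $z$ are positive for small $s>0$. By \eqref{yzEqn} and the last equation in \eqref{ODEEqn}, they stay positive and $\max\{y,z\}$ does not increase. Hence the solution exists for all $s>0$ and (1) holds. The last equation in \eqref{ODEEqn} also shows that $w$ is bounded below for large $s$. So $f\to\infty$, and then $w\to\infty$. By \eqref{yzEqn}, $y\to0$, and so $w\sim s/2$. As $p\leq1/(2w)$ and $a$ is convex, $z=O(s^{-2})$. Using \eqref{yzEqn} again gives $y=O(s^{-4})$. Differentiating \eqref{yzEqn} shows inductively that $z^{(j)}=O(s^{-2-j})$ and $y^{(j)}=O(s^{-4-j})$.

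Define $r$ by $r'=r/(2w)$ and $r'\to1$. By \eqref{ODEEqn}, $r'=1+O(r^{-2})$ and $a=\lambda_\epsilon r(1+O(r^{-2}))$, with the corresponding bounds on derivatives. This proves (2). The convergence in (3) is continuous dependence on the initial data. Finally, convexity gives $\lambda_\epsilon\geq a_\epsilon'(s)$ for every $s$, and so $\lambda_\epsilon\to\infty$.
\end{proof}

\section{Almost isometries}
We write points of the upper half-space model of $\Hyp$ as $(x,t)$, with $x\in\Real^2$ and $t>0$. On the ends considered above, $t$ is locally comparable to $e^{-s/2}$.

\begin{lem}\label{BoundaryLem}
Let $U\subset\Real^2$ be open and connected and let $0<c<1$. Suppose $\iota\colon U\times(0,t_0)\to\Hyp$ pulls the hyperbolic metric back to itself up to an error that is $O(t^c)$ in $C^1$. Then $\iota$ extends continuously to $U\times\{0\}$ by a local conformal diffeomorphism $F\colon U\to S^2$, and $F$ is injective if $\iota$ is. Two such maps with the same $F$ are at distance $O(t^c)$. This holds locally uniformly in $x$, and uniformly if $U=\Real^2$.
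\end{lem}

\begin{proof}
For $z=(x,t)$ with $t$ small, there is an isometry $J_z$ within $O(t^c)$ of $\iota$ on a ball of fixed large radius about $z$. Suppose $z'$ is a bounded distance from $z$. After conjugating by the similarity that takes $z$ to $(0,1)$, the M\"obius map $J_z^{-1}J_{z'}$ is within $O(t^c)$ of the identity. So, on the Euclidean half-ball of radius $4t$ about $x$, it differs from the identity by $O(t^{1+c})$, and its first and second derivatives differ from those of the identity by $O(t^c)$ and $O(t^{c-1})$.

Compose these maps along the points $z_n=(x',2^{-n}t)$. The values and differentials of $J_{z_n}$ at $x'$ converge, the latter to a non-zero conformal linear map. The limit value $F(x')$ is the limit of $\iota$ at $x'$, and
\begin{equation}\label{MobiusEqn}
|J_z^{-1}F(x')-x'|\leq Ct^{1+c}\quad\mbox{for }|x'-x|\leq t.
\end{equation}
The second derivatives of $J_{z_n}$ near $x'$ are $O((2^{-n}t)^{c-1})$. Together with \eqref{MobiusEqn}, this shows that $F$ is differentiable and that its differential is the limiting conformal map.

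If $\iota'$ has the same boundary values, then \eqref{MobiusEqn} shows that the rescaled map $J_z^{-1}J_z'$ is within $O(t^c)$ of the identity. This gives the distance estimate. Finally, suppose $F(x)=F(x')$ with $x\neq x'$. The vertical rays over $x$ and $x'$ are mapped to quasi-geodesics with the same endpoint, which therefore stay a bounded distance apart. For fixed $R$ and small $t$, the image of the $R$-ball about $(x,t)$ contains the $R/2$-ball about $\iota(x,t)$, while the $R$-ball itself misses the ray over $x'$. So $\iota$ is not injective.
\end{proof}

\begin{rem}\label{PatchRem}
Consider maps between manifolds of bounded geometry that are isometric up to an error $\delta$ in $C^4$. The second derivatives of such a map are given by a difference of Christoffel symbols. Hence, two of them that are within distance $\delta$ on a ball are within $C\delta$ in $C^5$ on a smaller ball. If such maps are given on the members of a uniformly locally finite cover, and are within distance $\delta$ on the overlaps, then their center of mass \cite{Kar} with respect to a uniform partition of unity is isometric up to $C\delta$ in $C^4$. This is what we mean by \emph{patching}.
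\end{rem}

\begin{thebibliography}{99}
\bibitem{AC} G. Anderson and B. Chow, \emph{A pinching estimate for solutions of the linearized Ricci flow system on 3-manifolds}, Calc. Var. Partial Differential Equations 23 (2005).
\bibitem{AK} S. Angenent and D. Knopf, \emph{Ricci solitons, conical singularities, and nonuniqueness}, Geom. Funct. Anal. 32 (2022).
\bibitem{BGS} W. Ballmann, M. Gromov and V. Schroeder, \emph{Manifolds of nonpositive curvature}, Birkh\"auser, 1985.
\bibitem{BC} R. Bamler and E. Chen, \emph{Degree theory for 4-dimensional asymptotically conical gradient expanding solitons}, arXiv:2305.03154.
\bibitem{BW} J. Bernstein and L. Wang, \emph{An integer degree for asymptotically conical self-expanders}, Calc. Var. Partial Differential Equations 62 (2023).
\bibitem{Bes} M. Bestvina, \emph{Degenerations of the hyperbolic space}, Duke Math. J. 56 (1988).
\bibitem{BF} M. Bestvina and M. Feighn, \emph{Stable actions of groups on real trees}, Invent. Math. 121 (1995).
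\bibitem{Bra} A. Brandt, \emph{Interior Schauder estimates for parabolic differential- (or difference-) equations via the maximum principle}, Israel J. Math. 7 (1969).
\bibitem{Bre} S. Brendle, \emph{Rotational symmetry of self-similar solutions to the Ricci flow}, Invent. Math. 194 (2013).
\bibitem{Bry} R. Bryant, \emph{Ricci flow solitons in dimension three with $SO(3)$-symmetries}, notes, 2005.
\bibitem{CMZ} P.-Y. Chan, Z. Ma and Y. Zhang, \emph{Hamilton--Ivey estimates for gradient Ricci solitons}, arXiv:2112.11025.
\bibitem{Cho} O. Chodosh, \emph{Expanding Ricci solitons asymptotic to cones}, Calc. Var. Partial Differential Equations 51 (2014).
\bibitem{CDS} R. Conlon, A. Deruelle and S. Sun, \emph{Classification results for expanding and shrinking gradient K\"ahler--Ricci solitons}, Geom. Topol. 28 (2024).
\bibitem{Der} A. Deruelle, \emph{Smoothing out positively curved metric cones by Ricci expanders}, Geom. Funct. Anal. 26 (2016).
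\bibitem{DOS} A. Deruelle, T. Ozuch and F. Schulze, \emph{Non self-similar solutions to the Ricci flow coming out of metric cones}, arXiv:2611.16976.
\bibitem{DS} A. Deruelle and F. Schulze, \emph{A relative entropy and a unique continuation result for Ricci expanders}, arXiv:2101.02638.
\bibitem{Eps} C. Epstein, \emph{Envelopes of horospheres and Weingarten surfaces in hyperbolic 3-space}, preprint, 1984.
\bibitem{Kap} M. Kapovich, \emph{Hyperbolic manifolds and discrete groups}, Birkh\"auser, 2001.
\bibitem{Kar} H. Karcher, \emph{Riemannian center of mass and mollifier smoothing}, Comm. Pure Appl. Math. 30 (1977).
\bibitem{Koi} N. Koiso, \emph{Non-deformability of Einstein metrics}, Osaka J. Math. 15 (1978).
\bibitem{LT} L. Lavoyer and A. Thompson, \emph{Linear stability of steady and expanding K\"ahler--Ricci solitons}, arXiv:2609.21472.
\bibitem{LW} J. Lott and P. Wilson, \emph{Note on asymptotically conical expanding Ricci solitons}, Proc. Amer. Math. Soc. 145 (2017).
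\bibitem{Lu} P. Lu, \emph{A local curvature bound in Ricci flow}, Geom. Topol. 14 (2010).
\bibitem{Mar} A. Marden, \emph{The geometry of finitely generated Kleinian groups}, Ann. of Math. 99 (1974).
\bibitem{MS} J. Morgan and P. Shalen, \emph{Degenerations of hyperbolic structures, III}, Ann. of Math. 127 (1988).
\bibitem{MT} J. Morgan and G. Tian, \emph{Ricci flow and the Poincar\'e conjecture}, Amer. Math. Soc., 2007.
\bibitem{Pau} F. Paulin, \emph{Topologie de Gromov \'equivariante, structures hyperboliques et arbres r\'eels}, Invent. Math. 94 (1988).
\bibitem{PRS} S. Pigola, M. Rimoldi and A. Setti, \emph{Remarks on non-compact gradient Ricci solitons}, Math. Z. 268 (2011).
\bibitem{Ram} D. Ramos, \emph{An asymptotically cusped three dimensional expanding gradient Ricci soliton}, preprint, 2012.
\bibitem{White} B. White, \emph{The space of $m$-dimensional surfaces that are stationary for a parametric elliptic functional}, Indiana Univ. Math. J. 36 (1987).
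\end{thebibliography}

\end{document}
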